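\documentclass{amsart}

\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{a4wide}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\id}{\mathrm{id}}
\renewcommand{\labelenumi}{(\roman{enumi})}
\begin{document}

\title[The classification of open prequantized balls]
{The classification of open prequantized balls up to contactomorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent
In 1991 Eliashberg showed that the open contact solid tori $B^2(R)\times S^1$ are classified by $1/R$ modulo $\Z$. We prove that the same is true for $B^{2n}(R)\times S^1$ in every dimension, and extend the classification to non-resonant ellipsoids. We also prove that, for a closed negatively curved manifold $Q$, the open contact manifold $S^*Q\times B^{2n}(R)$ determines the marked length spectrum of $Q$ divided by $R$. The proofs use generating functions at integer values of the contact action.
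\end{abstract}

\maketitle

\section{Introduction}

One of the first rigidity theorems for open contact manifolds is Eliashberg's classification of solid tori \cite{E}. To state it, write $\zeta=x+iy$ for the points of $\C^n=\R^{2n}$, and set
$$I_j=\pi|\zeta_j|^2,\qquad \lambda_0=\tfrac12\sum_j(x_jdy_j-y_jdx_j),\qquad B^{2n}(R)=\{I_1+\dots+I_n<R\}.$$
Let $S^1=\R/\Z$, and give $\R^{2n}\times S^1$ the contact form $dt+\lambda_0$. Eliashberg proved that $B^2(R_1)\times S^1$ and $B^2(R_2)\times S^1$ are contactomorphic if and only if $1/R_1-1/R_2$ is an integer. The number $1/R$ is the slope of the characteristic foliation on the boundary torus. The difficulty is to recover it from the interior, since a contactomorphism of open manifolds need not extend to the boundary.

In higher dimension the \emph{prequantized balls} $B^{2n}(R)\times S^1$ have been studied intensively since the work of Eliashberg, Kim and Polterovich \cite{EKP}. By \cite{EKP}, Chiu \cite{Chiu} and Fraser \cite{Fr}, for $n\geq2$ such a domain can be squeezed into itself exactly when $R<1$; see also \cite{S11,FSZ,Zh} and the survey \cite{U}. These results concern compactly supported contactomorphisms of the ambient manifold. They do not say which prequantized balls are isomorphic as abstract contact manifolds. Indeed, the twist maps of \cite{EKP} identify two of them whenever $1/R_1-1/R_2\in\Z$, and so embed each of them in every other. In particular no numerical invariant that is monotone under contact embeddings can tell them apart. To our knowledge, whether Eliashberg's theorem holds for $n\geq2$ has remained open.

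This is the simplest case of a more general question. For a closed contact manifold $(M,\alpha)$, the product $M\times B^{2n}(R)$ with the form $\alpha+\lambda_0$ is the model neighborhood of a contact submanifold with trivial normal bundle, and one can ask whether its size is a contact invariant. Niederkr\"uger and Presas \cite{NP} showed that size matters for fillability when $M$ is an overtwisted $3$-manifold. Invariants of some other open contact manifolds were defined by Fauteux-Chapleau and Helfer \cite{FH}, and Eyll, Fritsch and Zehmisch \cite{EFZ} compared certain domains under contactomorphisms that extend to the boundary. In the symplectic category, open ellipsoids were classified by Floer, Hofer and Wysocki \cite{FHW}.

Our starting point is the idea behind Sandon's integer valued metric \cite{S10}, which comes from \cite{S11} and builds on Bhupal \cite{B}. The critical points of a generating function of a contactomorphism of $\R^{2n}\times S^1$ are not preserved by conjugation, but those with \emph{integer} critical value are, because they are fixed points at which the contact form is preserved. Hence no critical value crosses an integer while one conjugates by a contact isotopy, and integer parts of spectral numbers are invariants. We need to conjugate by a contact embedding that may not come from any ambient isotopy. We therefore deform the Hamiltonian instead of the conjugating map, along a ray on which a given integer level $k$ is crossed exactly once. The homology at level $k$ is then determined by a single Conley--Zehnder index, and an arbitrary embedding can change this index only by a term linear in $k$. Up to such a term, the integer parts $\lfloor k/R\rfloor$ become intrinsic.

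The main result of this article is the following.

\begin{thm}\label{balls}
For every $n\geq1$, the open manifolds $B^{2n}(R_1)\times S^1$ and $B^{2n}(R_2)\times S^1$ are contactomorphic if and only if $1/R_1-1/R_2\in\Z$.
\end{thm}

More generally, for $\theta\in[0,\infty)^n$ let $E_\theta=\{\theta\cdot I<1\}$ and $U_\theta=E_\theta\times S^1$. This family contains the prequantized ellipsoids and cylinders, as well as $\R^{2n}\times S^1$. Call $\theta$ \emph{non-resonant} if $\theta_i+\theta_j\in\Z$ happens only when $2\theta_i\in\Z$. This holds for balls, for generic $\theta$, and whenever all the capacities $1/\theta_j$ are at least $2$. We write $\{x\}=x-\lfloor x\rfloor$.

\begin{thm}\label{ellipsoids}
Let $\theta,\theta'\in[0,\infty)^n$.
\begin{enumerate}
\item If $U_\theta$ and $U_{\theta'}$ are contactomorphic, then $\sum_j\{k\theta_j\}=\sum_j\{k\theta'_j\}$ for all integers $k\geq1$.
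\item If $\theta$ is non-resonant, then $U_\theta$ and $U_{\theta'}$ are contactomorphic if and only if $\theta'\equiv\theta$ modulo $\Z^n$ after a permutation of the coordinates.
\end{enumerate}
\end{thm}

We do not obtain a complete classification when $\theta$ and $\theta'$ are both resonant; see the end of Section \ref{class}. The same method applies to neighborhoods of unit cotangent bundles, with their canonical contact forms. For $\gamma$ in the fundamental group of a closed negatively curved manifold, let $\ell(\gamma)$ be the length of the closed geodesic in its free homotopy class.

\begin{thm}\label{geod}
Let $(Q,g)$ and $(Q',g')$ be closed connected negatively curved manifolds of dimension $d\geq2$. If $S^*Q\times B^{2n}(R)$ and $S^*Q'\times B^{2n}(R')$ are contactomorphic, then there is an isomorphism $\varphi:\pi_1(Q)\to\pi_1(Q')$ such that $\ell(\gamma)/R=\ell'(\varphi(\gamma))/R'$ for all $\gamma\neq1$. In particular:
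\begin{enumerate}
\item for a fixed metric, different values of $R$ give non-contactomorphic neighborhoods;
\item for orientable surfaces, the two neighborhoods are contactomorphic if and only if $(Q,g/R^2)$ and $(Q',g'/R'^2)$ are isometric.
\end{enumerate}
\end{thm}

We will prove all three theorems with contactomorphisms replaced by \emph{contact homeomorphisms}\footnote{For other $C^0$ properties of Sandon's invariants, see Serraille and Stojisavljevi\'c \cite{SS}.}. By this we mean homeomorphisms that are, on each relatively compact open set, uniform limits of contact embeddings. No condition on coorientations is imposed.

The plan of the article is the following. In Section \ref{prel} we construct generating functions for contact isotopies of the cosphere bundle of $S^1\times\R^{m-1}$, and in Section \ref{inv} we study their homology at an integer level. Section \ref{radial} describes the Hamiltonians that cross this level only once. In Section \ref{fill} we deduce an index identity for contact embeddings that almost fill their target. The theorems are proved in the last two sections.

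\section{Preliminaries on generating functions}\label{prel}

We use Chaperon's method of broken geodesics \cite{Ch}, applied to homogeneous Hamiltonians as in Givental \cite{Gi}. Let $e=(1,0,\dots,0)\in\R^m$ and $X=\R^m/\Z e$. Loops in $X$ have a \emph{degree} in $\Z$. In this section and the next, a \emph{Hamiltonian} is a smooth function $H(q,p)$ on $T^*X\setminus0$ that is positively homogeneous of degree one in $p$ and vanishes for $q$ outside a compact set. Its flow $\phi_H^t$, given by $\dot q=\partial_pH$ and $\dot p=-\partial_qH$, is the lift of a contact isotopy of the cosphere bundle $S^*X$.

Fix an integer $k\geq1$. A \emph{$k$-orbit} of $H$ is a $1$-periodic orbit whose projection to $X$ has degree $k$. We denote by $C(H)\subset S^*X$ the set of initial points of $k$-orbits, modulo scaling\footnote{If $m=n+1$ and $H$ is supported in $\{p_1>0\}\cong\R^{2n}\times S^1$, then $C(H)$ is the set of translated points of contact action $k$ in the sense of \cite{S10}.}. For a $k$-orbit $z$, let $\mu(z)$ be the Conley--Zehnder index of the path $d\phi_H^t(z(0))$, $t\in[0,1]$, in the version of Robbin and Salamon \cite{RS}. It is normalized so that the flow of a small positive definite quadratic form on $\R^{2m}$ has index $m$.

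Let $\mathcal F$ be the convex hull of finitely many Hamiltonians, one of which is $0$. Choose a large integer $\nu$. For $H\in\mathcal F$ lift $\phi_H^{1/\nu}$ to $T^*\R^m\setminus0$ and write it as $(q,p)\mapsto(q',p')$. For each $p$ the map $q\mapsto q'$ is $C^1$-close to the identity, uniformly in $p$ and $H$. So we can regard $W_H=\langle p,q'-q\rangle$ as a function of $(q',p)$. Since $p'dq'=p\,dq$, we have
\begin{equation}\label{gen}
q'-q=\partial_pW_H(q',p),\qquad p-p'=\partial_{q'}W_H(q',p).
\end{equation}
The function $W_H$ is homogeneous of degree one in $p$, descends to $X$, and vanishes for $q'$ outside a compact subset of $X$ independent of $H$. For $\nu$ large, $|\partial_{q'}W_H|\leq|p|/2$. For a family $H_u$, the first variation of the action gives
\begin{equation}\label{var}
\partial_uW_{H_u}(q',p)=\int_0^{1/\nu}\partial_uH_u\,dt,
\end{equation}
where the integral is along the trajectory with initial momentum $p$ and final position $q'$.

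Let $\mathcal B$ be the quotient of $(\R^m)^\nu$ by the diagonal action of $\Z e$. For $\mathbf q=(q_0,\dots,q_{\nu-1})\in\mathcal B$ and $\mathbf p=(p_0,\dots,p_{\nu-1})\in\R^{m\nu}$ we set $q_\nu=q_0+ke$, $p_\nu=p_0$ and $\Delta\mathbf q=(q_{i+1}-q_i)_i$. Choose a smooth function $\chi:[0,1]\to[0,1]$ that vanishes near $0$ and equals $1$ on $[2^{-\nu}/\sqrt\nu,1]$. For $\mathbf p\neq0$ define
$$S_H(\mathbf q,\mathbf p)=\langle\mathbf p,\Delta\mathbf q\rangle-\sum_{i=0}^{\nu-1}\chi\Big(\frac{|p_i|}{|\mathbf p|}\Big)W_H(q_{i+1},p_i).$$
This function is smooth, and homogeneous of degree one in $\mathbf p$. Let $D=\mathcal B\times\{|\mathbf p|\leq1\}$ and $\Sigma=\partial D$.

\begin{lemma}\label{basic}
The functions $S_H$, $H\in\mathcal F$, have the following properties.
\begin{enumerate}
\item The critical points of $S_H|_\Sigma$ with critical value $0$ correspond to the points of $C(H)$. If $z$ is the corresponding $k$-orbit and $v=\dim\ker\big(d\phi_H^1(z(0))-\id\big)$, then the critical point has nullity $v-1$ and index $m\nu+\mu(z)-v/2$.
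\item If $H\leq H'$ then $S_H\geq S_{H'}$. At a critical point as in (i), $\frac{d}{ds}\big|_{s=1}S_{sH}=-H(z(0))$.
\item There are a compact set $K\subset\mathcal B$ and $\eta>0$, independent of $H$, such that the derivative of $S_H|_\Sigma$ along the fibers of $\Sigma\to\mathcal B$ is non-zero at all points over $\mathcal B\setminus K$ where $|S_H|<\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By Euler's identity, a critical point of $S_H|_\Sigma$ with value $0$ is the same as a critical point of $S_H$ lying on $\Sigma$. At such a point the equations $\partial_{\mathbf q}S_H=0$ give $|p_i-p_{i+1}|\leq|p_i|/2$ for all $i$. Going around the cycle we get $|p_i|>2^{-\nu}|\mathbf p|/\sqrt\nu$, so all the factors $\chi$ are equal to $1$ nearby. By (\ref{gen}), the critical point equations then say that $\phi_H^{1/\nu}(q_i,p_i)=(q_{i+1},p_{i+1})$ for all $i$. Linearizing, we see that the Hessian of $S_H$ has nullity $v$. Its kernel contains the radial direction, so restriction to $\Sigma$ lowers the nullity by one and does not change the index.

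The index formula is classical \cite{V,Ma}, and we recall the argument. Let $\Psi(s)=d\phi_H^s(z(0))$. It is the product of $\nu$ linear maps $\psi_i(s)$, the differentials of $\phi_H^{s/\nu}$ along the orbit. These are generated, as in (\ref{gen}), by quadratic forms $W_{i,s}$. Consider the quadratic form
$$P_s=\sum_{i\in\Z/\nu}\big(\langle p_i,q_{i+1}-q_i\rangle-W_{i,s}(q_{i+1},p_i)\big)$$
on $\R^{2m\nu}$. Then $P_0$ has signature $0$, $2P_1$ is the Hessian of $S_H$, and $\ker P_s\cong\ker(\Psi(s)-\id)$. The derivative $\partial_sW_{i,s}$ is the quadratic Hamiltonian of the path $\psi_i(s)$, so the restriction of $-\partial_sP_s$ to $\ker P_s$ is a positive multiple of the crossing form of $\Psi$. Counting crossings, after a perturbation with fixed endpoints, we find that $P_1$ has signature $-2\mu(z)$. Hence its index is $m\nu+\mu(z)-v/2$.

(ii) This follows from (\ref{var}), since $\chi\geq0$ and $H$ is constant along $z$.

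(iii) The difference $\partial_{\mathbf p}S_H-\Delta\mathbf q$ is uniformly bounded, and it vanishes unless some $q_i$ lies in a fixed compact subset of $X$. Moreover $|\Delta\mathbf q|\geq k/\sqrt\nu$, because the components of $\Delta\mathbf q$ add up to $ke$. The set of $\mathbf q\in\mathcal B$ with some $q_i$ in a given compact set and $|\Delta\mathbf q|$ below a given bound is compact. Hence $|\partial_{\mathbf p}S_H|\geq\eta:=k/\sqrt\nu$ outside a compact set $K$. On $\Sigma$ the radial component of $\partial_{\mathbf p}S_H$ equals $S_H$, and the claim follows.
\end{proof}

\section{The groups $G_*(H)$}\label{inv}

We keep $k$, $\mathcal F$ and $\nu$ fixed, and use homology with coefficients in $\Z_2$. For $H\in\mathcal F$ let $\Sigma_H^a=\Sigma\cap\{S_H\leq a\}$, and define
$$G_*(H)=H_*(D,\Sigma_H^0).$$
If $H\leq H'$ then $\Sigma_H^0\subset\Sigma_{H'}^0$, which gives a homomorphism $G_*(H)\to G_*(H')$. These homomorphisms compose in the obvious way. Since $\Delta\mathbf q\neq0$, the set $\Sigma_0^0$ is a bundle of closed hemispheres over $\mathcal B$. Thus $G_*(0)=0$.

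\begin{lemma}\label{deform}
Let $(H_u,a_u)$, $u\in[0,1]$, be a smooth path in $\mathcal F\times(-\eta,\eta)$ such that $a_u$ is a regular value of $S_{H_u}|_\Sigma$ for all $u$. Then $H_*(D,\Sigma_{H_0}^{a_0})\cong H_*(D,\Sigma_{H_1}^{a_1})$. If the sets $\Sigma_{H_u}^{a_u}$ increase with $u$, then the inclusion induces an isomorphism.
\end{lemma}

\begin{proof}
By a partition of unity there is a time-dependent vector field $Y_u$ on $\Sigma$ such that $dS_{H_u}(Y_u)=\partial_u(a_u-S_{H_u})$ along $\{S_{H_u}=a_u\}$. By Lemma \ref{basic}(iii) we can take it tangent to the fibers outside a compact set. The fibers are compact, so $Y_u$ is complete. Its flow $\psi_u$ maps $\Sigma_{H_0}^{a_0}$ onto $\Sigma_{H_u}^{a_u}$, and extends to $D$ using a collar. In the increasing case, $\psi_u$ is a homotopy inside $\Sigma_{H_1}^{a_1}$ from the inclusion to a homeomorphism.
\end{proof}

In particular $G_*$ does not change along a path of Hamiltonians without $k$-orbits. We now compute the effect of one crossing.

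\begin{lemma}\label{cross}
Let $b>1$ and $bH\in\mathcal F$. Suppose that $sH$ has no $k$-orbits for $s\in[0,b]\setminus\{1\}$, and that $C(H)$ is the circle traced by a single $k$-orbit $z$. Suppose also that $H(z(0))>0$ and that $\ker\big(d\phi_H^1(z(0))-\id\big)$ has dimension $2$. Then
$$G_*(bH)\cong H_{*-m\nu-\mu(z)}(S^1).$$
\end{lemma}

\begin{proof}
Write $S_s=S_{sH}|_\Sigma$. By Lemma \ref{basic}(i), the critical points of $S_1$ with value $0$ form a Morse--Bott circle $C$ of index $\iota=m\nu+\mu(z)-1$. Let $\varepsilon,\delta>0$ be small, and let $w$ be a critical point of $S_s$ with $|s-1|\leq\delta$ and $|S_s(w)|\leq\varepsilon$. By Lemma \ref{basic}(iii) and compactness, $w$ is close to $C$. The Morse--Bott condition then gives
$$\mathrm{dist}(w,C)=O(|dS_1(w)|)=O(|s-1|),$$
and so $S_1(w)=O(|s-1|^2)$. Therefore
$$S_s(w)=(s-1)\,\partial_s|_{s=1}S_s(w)+O(|s-1|^2).$$
By Lemma \ref{basic}(ii) the derivative on the right is negative near $C$. Hence $w\in C$ if $s=1$, and otherwise $S_s(w)$ is non-zero and has the sign of $1-s$.

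We can thus apply Lemma \ref{deform} to the segments from $(s,a)=(1\pm\delta,0)$ to $(1,\pm\varepsilon)$, and to the segments with $a=0$ and $s\in[0,1-\delta]$ or $s\in[1+\delta,b]$. This gives
$$H_*(D,\Sigma_H^{-\varepsilon})\cong G_*(0)=0,\qquad H_*(D,\Sigma_H^{\varepsilon})\cong G_*(bH).$$
By the exact sequence of the triple, $G_*(bH)\cong H_{*-1}(\Sigma_H^\varepsilon,\Sigma_H^{-\varepsilon})$. Morse--Bott theory applies, with a gradient-like field that is tangent to the fibers outside a compact set, and shows that the last group is $H_{*-1-\iota}(S^1)$.
\end{proof}

\section{Radial Hamiltonians on tubes}\label{radial}

We treat two kinds of closed contact manifolds $(M,\alpha)$ at the same time.
\begin{itemize}
\item[(a)] $Q=S^1$, and $M$ is the component $\{p>0\}$ of $S^*Q$, so that $(M,\alpha)=(S^1,dt)$. We set $d=1$, $\widehat Q=Q$ and $L=1$.
\item[(b)] $Q$ is closed, connected and negatively curved of dimension $d\geq2$, and $M=S^*Q$. A non-trivial orientation preserving element $\gamma\in\pi_1(Q)$ is chosen. We set $\widehat Q=\widetilde Q/\langle\gamma\rangle$ and $L=\ell(\gamma)$.
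\end{itemize}
For $\theta\in(0,\infty)^n$, the \emph{tube} $N=M\times E_\theta$ carries the contact form $\alpha+\lambda_0$ and the proper function $\rho=\theta\cdot I:N\to[0,1)$. Let $\widehat M$ and $\widehat N$ be the coverings induced by $\widehat Q\to Q$. In both cases $\widehat Q$ is diffeomorphic to $S^1\times\R^{d-1}$; in case (b) we use the normal exponential map of the axis of $\gamma$, and give $\gamma$ degree $1$. So loops in $\widehat N$ have a degree. There is a simple closed Reeb orbit $c$ of period $L$ in $\widehat M$ such that, for every $k\geq1$, the only closed Reeb orbit of degree $k$ is the $k$-th iterate of $c$.

Let $\sigma_t$ be the Reeb flow of $\alpha$. The symplectization of $N$ is $(0,\infty)\times N$ with the form $\tau(\alpha+\lambda_0)$. Since $\lambda_0=d(x\cdot y/2)-y\,dx$, the map
\begin{equation}\label{embed}
(\tau,w,x+iy)\longmapsto\big(\tau\,\sigma_{x\cdot y/2}(w);\,x,-\tau y\big)\in T^*Q\times T^*\R^n
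\end{equation}
is an open embedding that preserves the Liouville forms. It identifies $N$ with an open subset of $S^*(Q\times\R^n)$, and $\widehat N$ with an open subset of $S^*X$, where $X=\widehat Q\times\R^n\cong S^1\times\R^{m-1}$ and $m=d+n$. We denote by $\mathcal V$ the pullback under (\ref{embed}) of the vertical Lagrangian distribution. When we speak of the $k$-orbits of a Hamiltonian on the symplectization of $N$, we mean those of its lift to $\widehat N$.

For a compactly supported function $h$ on $[0,1)$, let $H_h=\tau h(\rho)$. Its flow preserves $\tau$ and $\rho$, and is given on $N$ by
\begin{equation}\label{flow}
(w,\zeta)\longmapsto\Big(\sigma_{t(h(\rho)-\rho h'(\rho))}(w),\ \big(e^{2\pi it\theta_jh'(\rho)}\zeta_j\big)_j\Big).
\end{equation}
Hamiltonians of this type were used by Traynor \cite{T} and Sandon \cite{S11} to compute the homology of balls.

Fix $k\geq1$ and put $\Lambda=kL$. Call a number $T$ \emph{exceptional} if $T\theta_j\in\Z$ for some $j$. We say that $r_0\in(0,1)$ is \emph{admissible} if the interval $(\Lambda,\Lambda/r_0]$ contains no exceptional number. Every $r_0$ close enough to $1$ is admissible. Fix such an $r_0$ and let $T=\Lambda/r_0$, so that $\lfloor T\theta_j\rfloor=\lfloor\Lambda\theta_j\rfloor$ for all $j$. A \emph{profile} is a smooth convex function $h:[0,1)\to[0,\infty)$ with compact support that equals $\Lambda-T\rho$ near $0$. Profiles form a convex set, and for every $r_1\in(r_0,1)$ there is a profile that is positive exactly on $[0,r_1)$.

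\begin{lemma}\label{profile}
Let $h$ be a profile. If $s\geq0$ and $s\neq1$, then $sH_h$ has no $k$-orbits. The only $k$-orbit of $H_h$, up to scaling and time shift, is $z(t)=(1,c(\Lambda t),0)$. The fixed space of its linearized time-one map has dimension $2$.
\end{lemma}

\begin{proof}
Let $g=sh$. Since $g-\rho g'\geq0$, formula (\ref{flow}) shows that on a $k$-orbit we have $g(\rho)-\rho g'(\rho)=\Lambda$, and that either $\rho=0$ or $T_1:=-g'(\rho)$ is exceptional. The first condition says that the tangent line to the graph of $g$ at $\rho$ is $u\mapsto\Lambda-T_1u$. By convexity this line lies below the graph.

If $s\leq1$, evaluating at $u=0$ gives $\Lambda\leq s\Lambda$. So $s=1$, and $h$ is affine on $[0,\rho]$. Then $T_1=T$, which is not exceptional, and so $\rho=0$.

If $s>1$ then $\rho>0$, because $g(0)\neq\Lambda$. As $g$ vanishes near $1$, we have $T_1>\Lambda$. On the other hand $\Lambda-T_1\rho=g(\rho)\geq h(\rho)\geq\Lambda-T\rho$, so $T_1\leq T$. This contradicts admissibility.

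Near $\zeta=0$ the flow of $H_h$ is the product of $\sigma_{\Lambda t}$ and the rotations $e^{-2\pi iT\theta_jt}$. The linearized time-one map fixes the Liouville and Reeb vectors. It is hyperbolic on $\ker\alpha$, and has no non-zero fixed vector in $\C^n$.
\end{proof}

Given a Lagrangian distribution $\mathcal L$ that is orientable along $z$, let $\mu(z;\mathcal L)$ be the Conley--Zehnder index of $z$ in a symplectic trivialization that sends $\mathcal L$ to a constant subspace. It does not depend on the choice of this trivialization. The index $\mu$ of Section \ref{prel} is the one given by the vertical distribution.

\begin{lemma}\label{index}
The orbit $z$ of Lemma \ref{profile} has index $\mu(z;\mathcal V)=-n-2\sum_j\lfloor kL\theta_j\rfloor$.
\end{lemma}

\begin{proof}
Along $\zeta=0$ the tangent bundle of the symplectization is the symplectic direct sum of three invariant subbundles: the plane spanned by the Liouville and Reeb vectors, $\ker\alpha$, and $\C^n$. By (\ref{embed}), $\mathcal V$ is the sum of the Liouville line, the vertical subbundle of $\ker\alpha$, and $i\R^n$. On the first summand the linearized flow is the identity, and has index $0$.

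The second summand is non-zero only in case (b). There it is the sum of the stable and unstable bundles, which are Lagrangian and transverse to the vertical. The vertical is therefore homotopic to the unstable bundle, through Lagrangians transverse to the stable one. So the index is that of a path of matrices $\mathrm{diag}(A,(A^{\top})^{-1})$. Such a path commutes with an anti-symplectic involution, and hence has index $0$.

The third summand contributes $-\sum_j(2\lfloor T\theta_j\rfloor+1)$, and $\lfloor T\theta_j\rfloor=\lfloor kL\theta_j\rfloor$.
\end{proof}

In case (a), for a ball and $k=1$, this is the degree in which the contact homology of \cite{EKP} is non-zero.

\section{Contact embeddings that almost fill a tube}\label{fill}

Let $N$ and $N'$ be two tubes of the same kind, with the same $d$ and $n$. We use primes for all objects attached to $N'$. Let $f:\{\rho<r\}\to N'$ be a contact embedding that preserves coorientations. We use the same letter for its lift to the symplectizations. We say that $f$ is \emph{compatible} if it induces an isomorphism $\pi_1(N)\to\pi_1(N')$ that maps $\pi_1(\widehat N)$ onto $\pi_1(\widehat N')$ and preserves degrees. In this case $f$ lifts to a degree preserving contact embedding of the coverings, whose image is the whole preimage of the image of $f$.

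The two Lagrangian distributions $\mathcal V$ and $f^*\mathcal V'$ have a Maslov class $\kappa_f\in H^1(\{\rho<r\};\Z)=H^1(M;\Z)$. By the loop property of the Conley--Zehnder index, with the appropriate choice of sign for $\kappa_f$, the orbit $z$ of Lemma \ref{profile} satisfies
\begin{equation}\label{maslov}
\mu(z;f^*\mathcal V')=\mu(z;\mathcal V)+k\langle\kappa_f,[c]\rangle
\end{equation}
whenever $f$ is compatible. Here $[c]$ is the class of the projection of $c$ to $M$.

\begin{prop}\label{main}
Let $k\geq1$, let $r_0$ be admissible for both $N$ and $N'$, and let $r_0<r\leq1$. Let $f:\{\rho<r\}\to N'$ be a coorientation preserving contact embedding whose image contains $\{\rho'\leq r_0\}$. In case (b) assume that $f$ is compatible; in case (a) this is automatic. Then
$$2\sum_j\lfloor kL\theta_j\rfloor-2\sum_j\lfloor kL'\theta'_j\rfloor=k\langle\kappa_f,[c]\rangle.$$
\end{prop}

\begin{proof}
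The image of $f$ is open, so it contains $\{\rho'\leq r_1\}$ for some $r_1\in(r_0,1)$. Choose a profile $h_1$ for $N'$ supported in $[0,r_1]$. Choose a profile $h$ for $N$ supported in $[0,r)$, such that $h(\rho)$ is positive on the compact set $f^{-1}(\{\rho'\leq r_1\})$. Let $F=H_h\circ f^{-1}$, extended by zero. Finally choose a profile $h_2$ for $N'$ such that $h_2(\rho')$ is positive on the support of $F$. Write $H_1$ and $H_2$ for the Hamiltonians of $h_1$ and $h_2$. By compactness there are $b,b_2>1$ with
\begin{equation}\label{sandwich}
2H_1\leq bF\leq b_2H_2.
\end{equation}

Extend these three functions by zero to $T^*(Q'\times\R^n)\setminus0$ using (\ref{embed}), and lift them to $T^*X'\setminus0$. Let $\mathcal F$ be the convex hull of the lifts and $0$. In case (a) we are now in the setting of Section \ref{prel}. In case (b) the lifts have to be cut off in the direction of $\widehat Q'$. The trajectories of all elements of $\mathcal F$ project to curves in $\widehat Q'$ of speed at most some constant $A$. The same holds after multiplying by any function $\beta:\widehat Q'\to[0,1]$. Since the curvature is bounded above by a negative constant, the loops of degree $k$ and length at most $A$ all lie within a bounded distance of the core geodesic of $\widehat Q'$, and hence in a compact set. Take $\beta$ with compact support and equal to $1$ near this set. Multiplication by $\beta$ preserves (\ref{sandwich}), and changes neither the $k$-orbits of the elements of $\mathcal F$ nor the Hamiltonians near these orbits. We perform it without changing the notation.

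By (\ref{sandwich}) we have homomorphisms
\begin{equation}\label{three}
G_*(2H_1)\longrightarrow G_*(bF)\longrightarrow G_*(b_2H_2).
\end{equation}
Every convex combination of $2h_1$ and $b_2h_2$ is a profile multiplied by a number $s>1$. By Lemma \ref{profile}, no Hamiltonian on the increasing segment from $2H_1$ to $b_2H_2$ has a $k$-orbit. So the composition (\ref{three}) is an isomorphism by Lemma \ref{deform}, and $G_*(2H_1)$ injects into $G_*(bF)$. By Lemmas \ref{cross}, \ref{profile} and \ref{index},
$$G_*(2H_1)\cong H_{*-m\nu-\mu'}(S^1),\qquad\mu'=-n-2\sum_j\lfloor kL'\theta'_j\rfloor.$$

The flow of $sF$ is conjugated by $f$ to that of $sH_h$ on the image of $f$, and is the identity elsewhere. In case (a) the image of $f$ contains the circle $\{\rho'=0\}$, so $f$ acts on $\pi_1=\Z$ by $\pm1$. By (\ref{flow}), $sH_h$ has no closed orbits of negative degree. So if the sign were negative, no $sF$ would have a $k$-orbit, and Lemma \ref{deform} would give $G_*(bF)=0$. This is impossible, and therefore $f$ is compatible.

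In both cases, then, the $k$-orbits of $sF$ are exactly the images under the lift of $f$ of the $k$-orbits of $sH_h$. By Lemma \ref{profile}, Lemma \ref{cross} applies to $F$, and the index of its $k$-orbit is $\mu=\mu(z;f^*\mathcal V')$. Using Lemma \ref{index} and (\ref{maslov}) we get
$$G_*(bF)\cong H_{*-m\nu-\mu}(S^1),\qquad\mu=-n-2\sum_j\lfloor kL\theta_j\rfloor+k\langle\kappa_f,[c]\rangle.$$
Each of the groups $G_*(2H_1)$ and $G_*(bF)$ is non-zero in exactly two consecutive degrees. Since the first injects into the second, $\mu=\mu'$.
\end{proof}

The next lemma produces the embeddings to which we will apply Proposition \ref{main}. The map $(q,p,\zeta)\mapsto(q,-p,\bar\zeta)$ in case (b), and the map $(t,\zeta)\mapsto(-t,\bar\zeta)$ in case (a), is a contact involution of $N'$ that preserves $\rho'$ and reverses the coorientation. In case (b) it covers the identity of $Q'$.

\begin{lemma}\label{approx}
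Let $\Phi:N\to N'$ be a contact homeomorphism and let $r_0<1$. Then there are $r\in(r_0,1)$ and a coorientation preserving contact embedding $f:\{\rho<r\}\to N'$ whose image contains $\{\rho'\leq r_0\}$, and which is homotopic either to $\Phi$ or to its composition with this involution.
\end{lemma}

\begin{proof}
Choose $r\in(r_0,1)$ such that $\Phi(\{\rho<r\})$ contains the compact connected set $Z=\{\rho'\leq r_0\}$. Let $f$ be a contact embedding of a neighborhood of $\{\rho\leq r\}$ that is uniformly close to $\Phi$. Then $f$ is homotopic to $\Phi$ on $\{\rho\leq r\}$, the set $f(\{\rho=r\})$ misses $Z$, and $f(\{\rho<r\})$ meets $Z$. The last set is open, with boundary $f(\{\rho=r\})$, so it contains $Z$. If $f$ reverses the coorientation, compose it with the involution.
\end{proof}

\section{Classification of prequantized balls and ellipsoids}\label{class}

We first recall the twist maps (compare \cite[Proposition 1.24]{EKP}). Let $w\in\Z^n$ be such that $\theta$ and $\theta+w$ both lie in $[0,\infty)^n$. On $U_\theta$ we have $1+w\cdot I>(\theta+w)\cdot I\geq0$, so we can define
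$$\Theta_w(\zeta,t)=\Big(\Big(\frac{e^{-2\pi iw_jt}\zeta_j}{\sqrt{1+w\cdot I}}\Big)_j,\ t\Big).$$
A direct computation gives $\Theta_w^*(dt+\lambda_0)=(dt+\lambda_0)/(1+w\cdot I)$, and shows that $\Theta_w$ is a contactomorphism from $U_\theta$ onto $U_{\theta+w}$ with inverse $\Theta_{-w}$. Together with permutations of the coordinates, this proves the ``if'' parts of Theorem \ref{balls} and Theorem \ref{ellipsoids}(ii).

\begin{proof}[Proof of Theorem \ref{ellipsoids}(i)]
After twisting we may assume that all $\theta_j$ and $\theta'_j$ are positive. Given $k$, choose $r_0$ admissible for both tubes, both for the integer $k$ and for the integer $1$. Let $f$ be given by Lemma \ref{approx}. Applying Proposition \ref{main} to $f$ for these two integers and eliminating $\kappa_f$, we get
$$\sum_j\lfloor k\theta_j\rfloor-\sum_j\lfloor k\theta'_j\rfloor=k\Big(\sum_j\lfloor\theta_j\rfloor-\sum_j\lfloor\theta'_j\rfloor\Big).$$
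In other words, the function $\delta(k)=\sum_j\{k\theta_j\}-\sum_j\{k\theta'_j\}$ satisfies $\delta(k)=k\,\delta(1)$ for all $k\geq1$. Since $\delta$ is bounded, it vanishes for all $k\geq1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{balls}]
For two balls, the equation $\delta(1)=0$ says that $n\{1/R_1\}=n\{1/R_2\}$.
\end{proof}

The remaining part of Theorem \ref{ellipsoids} is an arithmetic statement. The related problem of recovering the eigenvalues of a symplectic matrix from the indices of its iterates was studied by Ginzburg and G\"urel \cite{GG}. Let $B(x)=\{x\}-\frac12$ for $x\notin\Z$, and $B(x)=0$ for $x\in\Z$. We use a theorem of Davenport \cite{D}: if $\mathfrak m$ denotes the M\"obius function, then for every real $x$
\begin{equation}\label{dav}
\sum_{l=1}^\infty\frac{\mathfrak m(l)}{l}B(lx)=-\frac{\sin2\pi x}{\pi}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{ellipsoids}(ii)]
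Suppose that $U_\theta$ and $U_{\theta'}$ are contact homeomorphic, so that $\delta(k)=0$ for $k\geq1$. Choose integers $P\to\infty$ such that the rational coordinates of $P\theta$ and $P\theta'$ are integers, and the irrational ones tend to $0$ modulo $1$. The fractional part is continuous at irrational points, so $\delta(-k)=\lim\delta(P-k)=0$ for $k\geq1$. Now $\{x\}-\{-x\}=2B(x)$, while $\{x\}+\{-x\}$ is $0$ for $x\in\Z$ and $1$ otherwise. Hence for all $k\geq1$
\begin{equation}\label{parts}
\sum_jB(k\theta_j)=\sum_jB(k\theta'_j),\qquad\#\{j\mid k\theta_j\in\Z\}=\#\{j\mid k\theta'_j\in\Z\}.
\end{equation}
By (\ref{dav}), the first equation implies that $\sum_j\sin2\pi k\theta_j=\sum_j\sin2\pi k\theta'_j$ for all $k$.

For $x\in\R/\Z$, let $a(x)$ and $a'(x)$ be the numbers of coordinates of $\theta$ and $\theta'$ that are congruent to $x$. By linear independence of characters, $a(x)-a(-x)=a'(x)-a'(-x)$ for all $x$. If $2x\neq0$ and $a(x)>0$, then $a(-x)=0$ by non-resonance, and so $a'(x)\geq a(x)$. If $2x=0$ then $a'(x)=a(x)$, by the second equation in (\ref{parts}) for $k=1,2$. Thus $a'\geq a$ everywhere. Both functions have total sum $n$, so they are equal.
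\end{proof}

The non-resonance hypothesis marks a real limitation of the invariant in Theorem \ref{ellipsoids}(i). For $\theta=(x,1-x)$ with $x\in(0,1)$ irrational, we have $\{k\theta_1\}+\{k\theta_2\}=1$ for all $k\geq1$, whatever the value of $x$. We do not know whether the contactomorphism type of $U_{(x,1-x)}$ depends on the irrational number $x$.

\section{Neighborhoods of unit cotangent bundles}

\begin{proof}[Proof of Theorem \ref{geod}]
Let $\Phi$ be a contact homeomorphism from $N=S^*Q\times B^{2n}(R)$ to $N'=S^*Q'\times B^{2n}(R')$. The kernel of the surjection $\pi_1(N)\to\pi_1(Q)$ is cyclic: it is trivial for $d\geq3$, and generated by the fiber for $d=2$. The group $\pi_1(Q)$ has no non-trivial cyclic normal subgroup, because the axis of such a subgroup would be invariant under a cocompact group. So this kernel is the largest cyclic normal subgroup of $\pi_1(N)$. The same holds for $N'$, and therefore $\Phi$ induces an isomorphism $\varphi:\pi_1(Q)\to\pi_1(Q')$.

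Let $\gamma\neq1$ be a square in $\pi_1(Q)$, so that $\gamma$ and $\gamma'=\varphi(\gamma)$ both preserve orientation. Fix $k\geq1$. Choose $r_0$ admissible for $\gamma$ and $\gamma'$; it is then admissible for their inverses too. Let $f$ be given by Lemma \ref{approx}. It also induces $\varphi$, so it is compatible both for the pair $(\gamma,\gamma')$ and for the pair $(\gamma^{-1},\gamma'^{-1})$. Let $c$ and $\bar c$ be the Reeb orbits of $\gamma$ and $\gamma^{-1}$. By Proposition \ref{main},
$$k\langle\kappa_f,[c]\rangle=2n\big(\lfloor k\ell(\gamma)/R\rfloor-\lfloor k\ell'(\gamma')/R'\rfloor\big)=k\langle\kappa_f,[\bar c]\rangle.$$
The map $H_1(S^*Q;\R)\to H_1(Q;\R)$ is injective. This is clear for $d\geq3$, and for $d=2$ the fiber is a torsion class because the Euler characteristic of $Q$ is non-zero. Since $c$ and $\bar c$ project to opposite loops, $\langle\kappa_f,[c]\rangle=-\langle\kappa_f,[\bar c]\rangle$. Hence both pairings vanish, and
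$$\lfloor k\ell(\gamma)/R\rfloor=\lfloor k\ell'(\gamma')/R'\rfloor.$$
Dividing by $k$ and letting $k\to\infty$ gives $\ell(\gamma)/R=\ell'(\gamma')/R'$. As $\ell(\gamma^2)=2\ell(\gamma)$, the same identity holds for all $\gamma\neq1$.

Statement (i) follows by taking the minimum over $\gamma\neq1$. For (ii), we have shown that $\varphi$ matches the marked length spectra of $g/R^2$ and $g'/R'^2$. An isomorphism between fundamental groups of closed orientable surfaces is induced by a diffeomorphism. By the theorem of Otal \cite{O} and Croke \cite{Cr}, two negatively curved metrics on a closed orientable surface with the same marked length spectrum are isometric. This proves the ``only if'' part. Conversely, replacing $g$ by $g/R^2$ divides $\alpha$ by $R$, and the map $\zeta\mapsto\zeta/\sqrt R$ does the same to $\lambda_0$. So $S^*Q\times B^{2n}(R)$ is contactomorphic to the product of $B^{2n}(1)$ with the unit cotangent bundle of $g/R^2$, which depends only on the isometry class of $g/R^2$.
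\end{proof}

\end{document}
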